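\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newenvironment{claimproof}{\begin{proof}\renewcommand{\qedsymbol}{$\lrcorner$}}{\end{proof}}
\newcommand{\hc}{\mathrm{hc}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ot}{\bar\imath}

\title{Counting Hamiltonian cycles at and below Dirac's condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By Dirac's theorem, minimum degree $n/2$ forces a Hamiltonian cycle in a graph with $n\ge3$ vertices. If all but $k$ vertices have degree at least $n/2-k$, the existence of such a cycle is known to be decidable in time $c^k\cdot n^{O(1)}$. Approximate counting has lagged behind: the algorithm of Dyer, Frieze, and Jerrum (1998) needs minimum degree $(1/2+\alpha)n$ for a fixed $\alpha>0$.

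We close this gap. If all but $k$ vertices have degree at least $n/2-k$, then the Hamiltonian cycles can be counted with relative error $\varepsilon$, and sampled almost uniformly, in randomized time $c^k\cdot(n/\varepsilon)^{O(1)}$. The same holds for digraphs. The case $k=0$ gives a fully polynomial randomized approximation scheme for all graphs covered by Dirac's theorem.

The proof also shows that a graph of minimum degree $\delta\ge n/2$ has at least $n^{-O(1)}(\delta/n)^n\,n!$ Hamiltonian cycles. This is tight up to the polynomial factor, and improves the $e^{o(n)}$ error in a theorem of Cuckler and Kahn.
\end{abstract}

\section{Introduction}

Dirac~\cite{Dirac} proved that a graph with $n\ge 3$ vertices and minimum degree at least $n/2$ is Hamiltonian. Ghouila-Houri~\cite{GH} extended this to digraphs in which all in- and out-degrees are at least $n/2$. Below this bound Hamiltonian cycles need not exist, but for a while they remain easy to find. Jansen, Kozma, and Nederlof~\cite{JKN} solved {\sc Hamiltonian Cycle} in time $c^k\cdot n^{O(1)}$ for graphs of minimum degree $n/2-k$, and for graphs with at most $k$ vertices of degree below $n/2$. They conjectured that both relaxations can be made at once, and asked about digraphs. The conjecture was proved by Fomin, Golovach, Sagunov, and Simonov~\cite{FGSS}.

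These algorithms find one cycle. Here we ask how many cycles there are, and how to generate a random one. Exact counting is \#P-complete even far above Dirac's bound~\cite{DFJ}, so the natural goal is a fully polynomial randomized approximation scheme (FPRAS). Dyer, Frieze, and Jerrum~\cite{DFJ} gave one for minimum degree $(1/2+\alpha)n$, for every fixed $\alpha>0$. For minimum degree $(1/2-\alpha)n$ there is none unless $\mathsf{NP=RP}$, as the decision problem is $\mathsf{NP}$-hard. To our knowledge the range in between has been open, including Dirac's bound itself.

We show that approximate counting and sampling can be done in time $c^k\cdot n^{O(1)}$, under both relaxations at once, in graphs and in digraphs. The methods of the decision algorithms do not carry over. They add edges, discard vertices, or extend one convenient path cover, and none of these steps preserves the number of solutions.

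We outline the argument. A uniformly random \emph{cycle cover} can be generated in polynomial time, up to a small error~\cite{JSV}. Following~\cite{FS,DFJ}, one would like to generate covers until one of them is a single cycle. Below Dirac's bound this can take $n^{\Omega(k)}$ trials. (Add $k/3$ disjoint paths $z\to a\to b$ to a complete digraph. Join each $z$ to the complete digraph in both directions, and give each $b$ one arc to $a$ and one arc to a private vertex of the complete digraph. A cover gains a factor of about $n$ for every 2-cycle $aba$ that it uses.)

We therefore first choose $O(k)$ critical arcs, called the \emph{seed}, and only then extend them to a random cover. Two things must be shown. First, the extension is a single cycle with probability $2^{-O(k)}n^{-O(1)}$. For this we split the digraph into at most two well-connected clusters, and analyze switchings that merge cycles. Second, the seed can be drawn with probability roughly proportional to its number of extensions. This number may vary by a factor $n^{\Omega(k)}$, since the seed competes for vertices with the arcs between the clusters, of which a cover may use linearly many. We show that the competition is described, up to a factor $2^{O(k)}$, by explicit weights on single vertices. Seeds can then be drawn by color-coding.

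\subsection{Statement of results}

The \emph{semidegree} of a vertex is the smaller of its in-degree and out-degree. An $n$-vertex digraph $D$ is \emph{$k$-Dirac} if all but at most $k$ of its vertices have semidegree at least $n/2-k$. We write $\hc(D)$ for the number of Hamiltonian cycles of $D$. Undirected graphs are a special case: replacing each edge by two opposite arcs doubles the number of Hamiltonian cycles.

\begin{theorem}\label{thm:main}
There is a constant $c$ and a randomized algorithm that, given a $k$-Dirac digraph $D$ and $0<\varepsilon<1$, runs in time $c^k\cdot(n/\varepsilon)^{O(1)}$ and does the following.
\begin{enumerate}[(a)]
\item It outputs a number that lies in $(1\pm\varepsilon)\hc(D)$ with probability at least $3/4$.
\item If $D$ is Hamiltonian, it outputs a sample whose distribution is within total variation distance $\varepsilon$ of the uniform distribution on Hamiltonian cycles.
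\end{enumerate}
\end{theorem}

In particular, there is an FPRAS for $k=O(\log n)$. Every digraph is $n$-Dirac, so a polynomial dependence on $k$ would imply $\mathsf{NP=RP}$. Adding a universal vertex gives the same result for Hamiltonian paths.

The algorithm also applies at lower densities, in the presence of expansion. An $N$-vertex digraph is a \emph{robust $(\nu,\tau)$-outexpander}~\cite{KOT} if, for every vertex set $X$ with $\tau N\le|X|\le(1-\tau)N$, at least $|X|+\nu N$ vertices have at least $\nu N$ in-neighbors in $X$.

\begin{theorem}\label{thm:exp}
Fix $0<\nu\le\tau\le1/4$. The conclusion of Theorem~\ref{thm:main} holds, with constants depending on $\nu$ and $\tau$, for digraphs $D$ given with a set $Z$ of at most $k$ vertices such that $D-Z$ is a robust $(\nu,\tau)$-outexpander of minimum semidegree at least $2\tau(n-|Z|)$.
\end{theorem}

For example, $D-Z$ may be any oriented graph of minimum semidegree $(3/8+\alpha)n$, for fixed $\alpha>0$~\cite{KO}. Our last result is combinatorial.

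\begin{theorem}\label{thm:ratio}
There is a constant $C$ such that the following hold for all $n\ge3$.
\begin{enumerate}[(a)]
\item In an $n$-vertex digraph of minimum semidegree at least $n/2$, at least an $n^{-C}$ fraction of all cycle covers are Hamiltonian cycles.
\item An $n$-vertex graph of minimum degree $\delta\ge n/2$ has at least $n^{-C}(\delta/n)^n\,n!$ Hamiltonian cycles.
\end{enumerate}
\end{theorem}

Part (b) is tight up to a polynomial factor: by Br\'egman's inequality~\cite{Bregman}, a $\delta$-regular graph has at most $(\delta!)^{n/\delta}\le n^{O(1)}(\delta/n)^n\,n!$ Hamiltonian cycles.

\subsection{Related work}

The first algorithm below Dirac's bound is due to H\"aggkvist~\cite{Hagg}, and runs in time $n^{O(k)}$. Fixed-parameter approximate counting was introduced by Arvind and Raman~\cite{AR}, who used color-coding to count small subgraphs; we draw seeds in the same way. Kleer, Patel, and Stroh~\cite{KPS} studied sampling by local switches. They showed that the switch chain is irreducible for minimum degree $n/2+7$, and rapidly mixing on dense monotone graphs.

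S\'ark\"ozy, Selkow, and Szemer\'edi~\cite{SSS} proved that graphs satisfying Dirac's condition have $2^{-O(n)}n!$ Hamiltonian cycles. Cuckler and Kahn~\cite{CK} improved this to $e^{-o(n)}(\delta/n)^n\,n!$. Our Theorem~\ref{thm:ratio}(b) uses their entropy inequality.

Comparing Hamiltonian cycles with cycle covers by switchings is the approach of Frieze and Suen~\cite{FS} and of~\cite{DFJ}. The dichotomy in Section~\ref{sec:clusters} is a version of the standard stability analysis for Dirac's condition (see e.g.~\cite{DKMOT}). The switchings in Section~\ref{sec:frames} are related to the shifted walks of Kelly, K\"uhn, and Osthus~\cite{KKO}.

\section{Preliminaries}

Digraphs have no loops or parallel arcs, but may have 2-cycles. Each vertex has two \emph{slots}, a \emph{tail} and a \emph{head}. The arc $uv$ uses the tail of $u$ and the head of $v$, so $D$ can be viewed as a bipartite graph on the slots. A \emph{matching} is a set of arcs using distinct slots, that is, a union of vertex-disjoint paths and cycles. A \emph{cover} is a matching with $n$ arcs. For arcs $e,f$ we write $e\to f$ if $D$ has an arc from the tail of $e$ to the head of $f$. We use $x\to f$ and $e\to y$ similarly for a tail $x$ and a head $y$.

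We use three standard tools.

\begin{lemma}[Jerrum, Sinclair, and Vigoda~\cite{JSV}]\label{lem:jsv}
The perfect matchings of an $n$-vertex bipartite graph can be counted with relative error $\varepsilon$ and failure probability $\xi$, and sampled within total variation distance $\xi$ of uniform, in randomized time polynomial in $n$, $1/\varepsilon$, and $\log(1/\xi)$.
\end{lemma}

\begin{lemma}[see~\cite{AYZ}]\label{lem:hash}
In time $2^{O(p)}N^{O(1)}$ one can construct $2^{O(p)}\log N$ colorings of an $N$-element set with $p$ colors, such that every subset of size at most $p$ is colored injectively by one of them.
\end{lemma}

\begin{lemma}[Supersaturation, see~\cite{ES}]\label{lem:super}
Fix $s,Q$ and $\alpha>0$. If $|E|\le n$, $n$ is large, and $\mathcal W\subseteq E^s$ has size at least $\alpha n^s$, then there are $\Omega(n^{sQ})$ sequences of pairwise disjoint $Q$-element sets $P_1,\dots,P_s$ with $P_1\times\dots\times P_s\subseteq\mathcal W$.
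\end{lemma}

Our switching arguments are double counts of the following kind. Suppose each member of a weighted set $\mathcal X$ can be modified in at least $a$ ways into a member of $\mathcal Y$, each modification multiplies the weight by at least $g$, and each member of $\mathcal Y$ arises at most $b$ times. Then the weight of $\mathcal X$ is at most $b/(ag)$ times the weight of $\mathcal Y$. We also use the bound
\begin{equation}\label{eq:prod}
\prod_{j\ge1}\max(1,A/j)=A^{\lfloor A\rfloor}/\lfloor A\rfloor!\le e^A .
\end{equation}

Hamiltonian cycles can be counted and sampled exactly in time $2^nn^{O(1)}$ by dynamic programming~\cite{HK}. We may therefore assume that $n$ is large and $1\le k\le\kappa n$, where the constant $\kappa>0$ is chosen after the constants $\gamma,t,\eta,\mu$ introduced below. For a $k$-Dirac digraph, $Z$ denotes the set of vertices of semidegree less than $n/2-k$.

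\section{Splitting the digraph into clusters}\label{sec:clusters}

Let $M$ be a matching, $x$ a tail, and $y$ a head. A \emph{connector} of length $t$ from $x$ to $y$ is a sequence of distinct arcs $e_1,\dots,e_t\in M$ with $x\to e_1\to\dots\to e_t\to y$. If $M$ uses neither $x$ nor $y$, a connector gives an augmenting path, which replaces $t$ arcs of $M$ by $t+1$ new arcs.

\begin{definition}
A \emph{cluster system} with constants $t\ge2$ and $\eta,\mu>0$ is a partition of the slots of $D-Z$ into one or two \emph{clusters}. Cluster $i$ consists of a set $L_i$ of tails and a set $R_i$ of heads, each of size at least $n/3$. An arc is \emph{internal} if both its slots are in the same cluster. Each cluster must satisfy the following.
\begin{enumerate}[({C}1)]
\item Some matching of its internal arcs leaves at most $\mu n$ of its slots unused.
\item Every matching of its internal arcs that leaves at most $50\mu n$ of its slots unused has at least $\eta n^t$ connectors of length $t$ from $x$ to $y$, for all $x\in L_i$ and $y\in R_i$.
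\end{enumerate}
\end{definition}

The two slots of a vertex may lie in different clusters. If there are two clusters, we write $\ot=3-i$. An arc from $L_i$ to $R_{\ot}$ is a \emph{cross arc of type $i$}, and $E_i$ is the number of such arcs. Each slot of $D-Z$ is incident with cross arcs of only one type. We put $h=|L_1|-|R_1|=|R_2|-|L_2|$.

\begin{lemma}\label{lem:clusters}
Let $\gamma>0$ be a sufficiently small constant. For a $k$-Dirac digraph, a cluster system with $t=2$ can be found in polynomial time. If it has one cluster, then $\eta$ and $\mu$ depend only on $\gamma$. If it has two clusters, then $\eta=10^{-7}$, $\mu=10^{-6}$, and the following hold.
\begin{enumerate}[({S}1)]
\item We have $0\le h\le3\sqrt\gamma\, n$ and $\min(E_1,E_2)\le6\sqrt\gamma\, n^2$. At most $6\sqrt\gamma\, n^2$ pairs in $(L_1\times R_1)\cup(L_2\times R_2)$ are non-arcs.
\item If $h\ge8k$, then every set of at most $15h$ slots is avoided by at least $nh/15$ arcs of type $1$.
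\end{enumerate}
\end{lemma}

\begin{proof}
We work in $D-Z$, where every slot has at least $n/2-2k$ neighbors. Call a partition $L_1,L_2,R_1,R_2$ a \emph{split} if all four sets have size within $\gamma n$ of $n/2$, at most $\gamma n^2$ pairs in $(L_1\times R_1)\cup(L_2\times R_2)$ are non-arcs, and $E_1\le\gamma n^2$. For each tail $x$ and head $y$, we test whether $R_1=N(x)$, $L_2=N(y)$, and their complements form a split.

\emph{Case 1: no test succeeds.} Put $\gamma'=\gamma/100$. We claim that any sets $X$ of tails and $Y$ of heads, both of size $\lceil(1/2-\gamma')n\rceil$, span at least $\gamma'n^2$ arcs. Suppose not. By the degree bound, at most $3\gamma'n^2$ arcs are missing between $X$ and the complement of $Y$, and likewise between the complement of $X$ and $Y$. Some $x\in X$ has at most $3\gamma'n$ neighbors in $Y$, so $N(x)$ differs from the complement of $Y$ in at most $9\gamma'n$ slots. Choose $y\in Y$ symmetrically. The test succeeds for $x$ and $y$, a contradiction.

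Take all slots of $D-Z$ as one cluster, with $\mu=\gamma'/100$ and $\eta=\gamma'/2$. By K\H{o}nig's theorem some matching leaves at most $8k$ slots unused, which gives (C1). In (C2), at least $(1/2-\gamma')n$ arcs $e$ of the matching satisfy $x\to e$, and as many arcs $f$ satisfy $f\to y$. Applying the claim to the tails of the former and the heads of the latter gives $\gamma'n^2-n$ connectors.

\emph{Case 2: we find a split.} At most $2\sqrt\gamma\,n$ slots are in more than $\sqrt\gamma\,n$ non-arcs inside their cluster. Move each of them to a cluster of the split in which it has at least $n/5$ neighbors. Now $|h|\le3\sqrt\gamma\,n$, and we rename the clusters so that $h\ge0$. While $h>0$ and some slot is incident with at least $n/1000$ arcs of type $1$, move that slot to the other cluster. Each such move decreases $h$ by one.

There are at most $5\sqrt\gamma\,n$ moves in total. Hence (S1) holds, and every slot ends with at least $n/2000$ neighbors in its cluster. By (S1), any maximal matching of a cluster satisfies (C1). In (C2) there are at least $(n/2000-50\mu n)^2-6\sqrt\gamma\,n^2-n\ge\eta n^2$ connectors.

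Finally, let $h\ge 8k$. Each slot of $L_1$ is in at least $n/2-2k-|R_1|$ arcs of type $1$, and each slot of $R_2$ is in at least $n/2-2k-|L_2|$. These two bounds add up to at least $h-4k\ge h/2$, so $E_1\ge nh/12$. No slot is in $n/1000$ arcs of type $1$, and $1/12-15/1000\ge1/15$. This gives (S2).
\end{proof}

\begin{lemma}\label{lem:expcluster}
For a digraph as in Theorem~\ref{thm:exp}, the slots of $D-Z$ form a cluster system with one cluster, whose constants depend only on $\nu$ and $\tau$.
\end{lemma}

\begin{proof}
Let $N=n-|Z|$, $\mu=\nu/400$, and $t=\lceil2/\nu\rceil+1$. Expansion and the degree bound imply Hall's condition, and hence (C1).

For (C2), let $A_1$ be the set of arcs $e$ of the matching with $x\to e$. Let $A_{j+1}$ be the set of its arcs $f$ such that $e\to f$ for at least $\nu N$ arcs $e\in A_j$. At most $\nu N/4$ slots are unused, so $|A_1|\ge\tau N$ and $|A_{j+1}|\ge\min(|A_j|,(1-\tau)N)+\nu N/2$. Thus $|A_t|\ge(1-\tau)N$, and at least $\tau N$ arcs $e\in A_t$ satisfy $e\to y$. Tracing back gives $\tau N(\nu N)^{t-1}$ sequences, of which only $O(n^{t-1})$ repeat an arc.
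\end{proof}

\section{Completing a frame}\label{sec:frames}

Fix a cluster system. A \emph{frame} is a matching of non-internal arcs that uses all slots of $Z$ and leaves equally many tails and heads unused in each cluster. The non-internal arcs of any cover form a frame. The \emph{weight} $w(F)$ is the number of covers with frame $F$. A frame is \emph{light} if it has at most $2\mu n$ arcs.

We first show that each arc of a frame costs a factor of order $n$, wherever it lies.

\begin{lemma}\label{lem:weights}
There is a positive function $\varphi$ on all sets of arcs such that $\varphi(F)=w(F)$ for every light frame $F$, and adding one arc to any set multiplies $\varphi$ by $\Theta(1/n)$.
\end{lemma}

\begin{proof}
Call a set $U$ of at most $12\mu n$ cluster slots \emph{balanced} if each cluster has equally many tails and heads outside $U$. Let $p(U)$ be the number of perfect matchings of the remaining cluster slots by internal arcs. We have $p(U)>0$: take the matchings from (C1), delete the arcs meeting $U$, and augment along connectors.

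\begin{claim}
If $U$ and $U'=U\cup\{x,y\}$ are balanced, where $x,y\notin U$ are a tail and a head of the same cluster, then $p(U)=\Theta(n)\,p(U')$.
\end{claim}

\begin{claimproof}
A matching counted by $p(U')$ can be augmented from $x$ to $y$ in at least $\eta n^t$ ways. Each result arises at most $n^{t-1}$ times, since two of its $t+1$ new arcs are identified by $x$ and $y$. Hence $p(U)\ge\eta n\,p(U')$.

At most $p(U')$ matchings counted by $p(U)$ match $x$ to $y$. In any other, delete the arcs at $x$ and $y$, and augment between their two former partners, in at least $\eta n^t$ ways. Each result arises at most $n^{t+1}$ times. Hence $p(U)\le(1+n/\eta)\,p(U')$.
\end{claimproof}

Let $F,F'$ be light frames, using the sets $U,U'$ of cluster slots. By adding at most $|U'\setminus U|$ slots to $U\cup U'$ we obtain a balanced set. It is reached from each of $U$ and $U'$ by $O(|F\triangle F'|)$ steps as in the claim. A cover with frame $F$ has $n-|F|$ internal arcs, so for some constant $C_0$,
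\[
w(F)\,n^{|F|}\le C_0^{|F\triangle F'|}\,w(F')\,n^{|F'|}.
\]
Now use the standard Lipschitz extension $\varphi(A)=n^{-|A|}\min_F C_0^{|A\triangle F|}w(F)n^{|F|}$, with the minimum taken over light frames. (If there are none, take $\varphi(A)=n^{-|A|}$.)
\end{proof}

An acyclic frame partitions the vertex set into paths, some of which are single vertices. Each path has two unused slots, the head of its first vertex and the tail of its last. The path is \emph{linking} if these are in different clusters. A frame is \emph{good} if it is acyclic and, in the case of two clusters, has a linking path. If a Hamiltonian cycle has a light frame, that frame is clearly good. The next lemma is a strong converse.

\begin{lemma}\label{lem:merge}
If $F$ is a good light frame, then at least $n^{-O(1)}w(F)$ covers with frame $F$ are Hamiltonian cycles.
\end{lemma}

\begin{proof}
Let $M$ be a cover with frame $F$. A \emph{ring} is a sequence $P_1,\dots,P_s$ of disjoint sets of internal arcs of $M$, all in one cluster, such that $e\to f$ whenever $e\in P_a$ and $f\in P_{a+1}$. Indices are taken modulo $s$. Deleting the arcs of a ring cuts the cycles that contain them into \emph{segments}. A segment \emph{belongs} to $P_a$ if it starts at the head of an arc of $P_a$ and ends at the tail of an arc of $P_a$. The ring is \emph{tidy} if at least $|P_a|-1$ segments belong to $P_a$, for every $a$.

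\begin{claim}\label{cl:tidy}
Let $s$ be a constant, and let $\mathcal W$ be a set of $\Omega(n^s)$ sequences $e_1\to\dots\to e_s\to e_1$ of internal arcs of $M$ in one cluster. For any $q_1,\dots,q_s\in\{2,3\}$ there are $\Omega(n^{q_1+\dots+q_s})$ tidy rings with $|P_a|=q_a$ and $P_1\times\dots\times P_s\subseteq\mathcal W$.
\end{claim}

\begin{claimproof}
Lemma~\ref{lem:super} gives $\Omega(n^{sQ})$ rings with parts of size $Q=9s$. It suffices to find a tidy ring inside each of them, since a tidy ring is contained in at most $n^{sQ-\sum q_a}$ of them.

List the arcs of $M$ cycle by cycle, each cycle in its order. Scan the list until nine arcs of some part have been seen. Keep these nine, and restart from the current position with the other parts. This yields nine arcs from each part, lying in pairwise disjoint intervals of the list. If three of the nine arcs of $P_a$ lie on one cycle, keep $q_a$ of these three. Otherwise the nine arcs meet at least five cycles, and three of these cycles lie entirely inside the interval. Keep one arc from each of $q_a$ such cycles. The resulting ring is tidy.
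\end{claimproof}

We use rings for two kinds of switchings. Neither changes the frame.

\emph{Merging.} Take a tidy ring with parts of size two, and delete its arcs. Form a directed multigraph on \emph{junctions} $1,\dots,s$, where junction $a$ represents the tails of $P_a$ and the heads of $P_{a+1}$. Each segment is an edge from the junction of its first slot to the junction of its last slot. All in- and out-degrees are two. The multigraph is connected, because a segment belonging to $P_a$ leads from junction $a-1$ to junction $a$. It therefore has an Euler tour. At a junction, every tail is adjacent to every head, so the tour joins all segments into one cycle.

\emph{Absorbing.} Let $\rho=\eta^2/(4t)$. Suppose a cycle $C$ of $M$ has $\ell$ internal arcs in cluster $i$, where $1\le\ell\le\rho n$, and let $e_0$ be one of them. Choose a connector $e_1,\dots,e_t$ from the tail of $e_0$ to the head of $e_0$, and a connector $e_{t+1},\dots,e_{2t}$ from the tail of $e_t$ to the head of $e_1$. At least $\eta^2n^{2t}/2$ such sequences avoid $C$. Claim~\ref{cl:tidy} gives $\Omega(n^{5t})$ tidy rings whose first $t$ parts have size three and whose other parts have size two.

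Delete $e_0$ and the arcs of such a ring. Concatenate a segment belonging to $P_t$, the path $C-e_0$, and a segment belonging to $P_1$ into one segment. In the junction multigraph, junctions $1,\dots,t-1$ now have in- and out-degree three, and the others have in- and out-degree two. Every part still has a segment belonging to it. So an Euler tour again joins all segments into one cycle. The number of cycles drops by at least $1$ and at most $5t$.

Given the resulting cover, $i$, and $\ell$, the switching can be undone in $O(n^{5t})$ ways. Indeed, there are at most $n$ choices for the last vertex of $C-e_0$, and then $\ell$ determines the first. This identifies two of the $5t+1$ new arcs. The others can be chosen in at most $n^{5t-1}$ ways, and their slots can be rematched in $O(1)$ ways.

\emph{Counting.} Let $N_j$ be the number of covers with frame $F$ and $j$ cycles. Every cycle has an internal arc, since $F$ is acyclic. If $j\ge2/\rho$, at least $j/2$ cycles have at most $\rho n$ arcs and can be absorbed. Give each absorbing switching the value $1/\ell$. As there are $\ell$ choices of $e_0$, a cover with $j$ cycles sends out total value $\Omega(jn^{5t})$. Any cover receives total value $O(n^{5t}\log n)$. Hence
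\[
N_j\le\frac Aj\max_{j'<j}N_{j'}\qquad\text{for }j\ge2/\rho,\text{ where }A=O(\log n).
\]
Now let $2\le j<2/\rho$. Since $F$ is good, two cycles of $M$ have internal arcs in a common cluster. If one of them has at most $\rho n$ arcs there, absorb it. Otherwise choose such an arc from each of the two cycles, and connectors between them in both directions. This gives $\Omega(n^{2t+2})$ closed sequences, so by Claim~\ref{cl:tidy} the two cycles can be merged. In either case we reduce the number of cycles by changing $O(1)$ arcs, so $N_j\le n^{O(1)}\max_{j'<j}N_{j'}$.

By~\eqref{eq:prod}, $w(F)=\sum_jN_j\le n^{O(1)}e^AN_1=n^{O(1)}N_1$.
\end{proof}

\section{Completing a seed}\label{sec:seeds}

A frame is a union $S\cup K$, where $S$ consists of the at most $2k$ arcs with an end in $Z$, and $K$ consists of cross arcs. Let $m_i$ be the number of arcs of type $i$ in $K$. With two clusters, the balance condition for a frame says that
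\begin{equation}\label{eq:balance}
m_1-m_2=d(S),\qquad\text{where }|d(S)-h|\le k .
\end{equation}
Here $d(S)$ is $h$, minus the number of slots of $L_1$ used by $S$, plus the number of slots of $R_1$ used by $S$.

Call the instance \emph{loose} if it has two clusters and either $h>200k$, or each of the two types contains a matching of size $500k$. Otherwise call it \emph{tight}. By~\eqref{eq:balance}, every frame of a tight instance has at most $1203k$ arcs, and is thus light. We define the set $\cS$ of \emph{seeds} as follows.
\begin{itemize}
\item In a tight instance, a seed is a good frame. A cover \emph{extends} it if it is the frame of the cover.
\item In a loose instance, a seed is an acyclic matching that uses all slots of $Z$ and consists of arcs with an end in $Z$. A cover \emph{extends} it if the cover contains it.
\end{itemize}
Seeds have $O(k)$ arcs, and each Hamiltonian cycle extends exactly one seed. Let $W(S)$ be the number of covers extending $S$. These covers correspond to the perfect matchings of an explicit bipartite graph.

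In a loose instance, let $W_m(S)$ count the covers that extend $S$ and have $m$ cross arcs. We first show that large $m$ can be ignored. This step determines $\gamma$.

\begin{lemma}\label{lem:heavy}
If $\gamma$ is small enough, then $W(S)\le2\sum_{m\le\mu n}W_m(S)$ for every seed $S$ of a loose instance.
\end{lemma}

\begin{proof}
Let $F=S\cup K$ be a frame with $|K|=|d(S)|$. By (S1) it is light. We first bound $w(F)$ from below.

Suppose $F$ leaves $N\ge n/4$ tails unused in a cluster, and let $a_j$ count the internal matchings of size $j$ on the unused slots of that cluster. If $N-j\ge\mu n$, then by (S1) such a matching can be extended by at least $(N-j)^2/2$ arcs, and each result arises at most $n$ times. Otherwise it can be augmented along a connector in at least $(N-j)^2\eta n^2$ ways, and each result arises at most $n^3$ times. In both cases $a_{j+1}\ge\eta(N-j)^2a_j/n$, so $a_N\ge(\eta/n)^NN!^2$. It follows that
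\[
w(F)\ge(\eta'n)^{n-|F|},\qquad\text{where }\eta'=\eta/(16e^2)\text{ does not depend on }\gamma .
\]
Consider a cover that extends $S$ and has more than $\mu n$ cross arcs. It contains a frame $F$ as above, and at least $a=\lceil\mu n/4\rceil$ further arcs of each type. For a given $F$, the number of such covers is at most
\[
\binom{\min(E_1,E_2)}{a}\,n^{\,n-|F|-a}\le(72\sqrt\gamma/\mu)^{\mu n/4}\,n^{\,n-|F|},
\]
which is at most $w(F)$ for small $\gamma$. Summing over $F$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:seed}
For every seed $S$, at least $2^{-O(k)}n^{-O(1)}W(S)$ covers extending $S$ are Hamiltonian cycles.
\end{lemma}

\begin{proof}
For tight instances this is Lemma~\ref{lem:merge}, so assume that the instance is loose. Let $T_j$ be the total weight of the frames $S\cup K$ with $|K|\le\mu n$ that contain exactly $j$ cycles.

\begin{claim}\label{cl:acyclic}
$\sum_jT_j\le2^{O(k)}\,n\,T_0$.
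\end{claim}

\begin{claimproof}
Let $F$ be such a frame with $j\ge1$ cycles and $f$ arcs. Since $S$ is acyclic, each cycle contains a cross arc. Choose a type $i$ that occurs in at least $j/2$ cycles. We open one of these cycles by deleting an arc of type $i$, and restore the balance in one of two ways.

\emph{Case 1: $m_{\ot}\ge f/(100k)$.} Also delete an arc of type $\ot$. In total there are at least $jf/(200k)$ choices, and by Lemma~\ref{lem:weights} the weight grows by a factor $\Omega(n^2)$. To undo the change, choose the arc of type $\ot$ and then a nontrivial path to be closed into a cycle. There are at most $n^2f$ ways to do so.

\emph{Case 2: $m_{\ot}<f/(100k)$.} We claim that at least $f+f^2/(100k)$ arcs of type $i$ avoid the slots of $F$. If $f\le100k$, then $h\le200k$ by~\eqref{eq:balance}. So type $i$ contains a matching of size $500k$, and at least $500k-2f\ge2f$ of its arcs avoid $F$. If $f>100k$, then $m_i-m_{\ot}\ge f-2k-2m_{\ot}\ge0.96f$. By~\eqref{eq:balance}, $i=1$ and $h\ge0.95f$. Now (S2) gives $nh/15\ge2f^2$ arcs, as $f\le2\mu n$.

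At most $f$ of these arcs close a path of $F$ into a cycle. Add any of the others. In total there are at least $jf^2/(200k)$ choices, and the weight changes by a constant factor. To undo the change, choose the added arc and the path to be closed, in at most $f^2$ ways.

In both cases the number of cycles drops by one or two. Double counting, separately for each case and each $f$, gives $T_j\le(A/j)\max_{j'<j}T_{j'}$ with $A=O(k)$. Now apply~\eqref{eq:prod}.
\end{claimproof}

\begin{claim}\label{cl:link}
Every acyclic frame $F=S\cup K$ can be made good by adding or deleting at most four cross arcs.
\end{claim}

\begin{claimproof}
Suppose $F$ has no linking path. Call a path of $F$ an \emph{$i$-path} if its two unused slots are in cluster $i$. Deleting one cross arc from such a path leaves two pieces, one of which is linking.

First let $m_1,m_2\ge2$. If two cross arcs of different types lie on different paths, delete them. Otherwise all cross arcs lie on one $i$-path. If an arc of type $\ot$ precedes an arc of type $i$ on it, delete these two; the first piece is linking. If not, delete two arcs of each type; the piece between the two deleted arcs of type $i$ is linking.

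Now let $\min(m_1,m_2)\le1$, so that $|F|\le h+5k$. If $h\le200k$, each type has a matching of size $90k$ that avoids the slots of $F$. Add such an arc of type $1$. It joins a $1$-path to a $2$-path, creating a linking path. Then add an arc of type $2$ that also avoids the ends of this path. If $h>200k$, delete an arc of type $1$ from some path $P$. By (S2), we can add another arc of type $1$ that avoids the slots of $F$ and the ends of $P$. It creates a linking path. No cycle is formed in either case.
\end{claimproof}

The change in Claim~\ref{cl:link} alters the weight by a factor $n^{O(1)}$ and can be undone in $n^{O(1)}$ ways. With Lemma~\ref{lem:heavy} and Claim~\ref{cl:acyclic}, this shows that the good light frames containing $S$ have total weight at least $2^{-O(k)}n^{-O(1)}W(S)$. Lemma~\ref{lem:merge} completes the proof.
\end{proof}

\section{Drawing a seed}\label{sec:draw}

Let $W^*=\sum_{S\in\cS}W(S)$. Ideally we would draw $S$ with probability $W(S)/W^*$. The following is enough.

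\begin{lemma}\label{lem:draw}
In time $2^{O(k)}n^{O(1)}$ we can either conclude that $W^*=0$, or construct a distribution $q$ on $\cS$ with
\[
W(S)\le2^{O(k)}n^{O(1)}\,q(S)\,W^*\qquad\text{for all }S\in\cS .
\]
Within the same time bound we can sample from $q$, and evaluate $q(S)$ for a given $S$.
\end{lemma}

The main step is to approximate $W_m(S)$, for large $m$, by a product over the slots of $S$. Consider a loose instance and fix $m$ with $100k\le m\le\mu n$. Call type $i$ \emph{abundant} if every set of at most $3m$ slots is avoided by at least $nm/40$ arcs of type $i$. For a slot $x\in L_i\cup R_{\ot}$, let $\Delta(x)$ be the number of cross arcs at $x$, and put
\[
\lambda(x)=\frac{\Delta(x)\,E_{\ot}}{m\,n^2},\qquad
\omega(x)=\begin{cases}1/\lambda(x)&\text{if type $i$ is not abundant and }\lambda(x)\ge4,\\ 1&\text{otherwise.}\end{cases}
\]
Informally, $\omega(x)$ is the probability that the cross arcs leave $x$ unused. Let $\omega(S)$ be the product of $\omega(x)$ over the cluster slots $x$ used by $S$.

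\begin{lemma}\label{lem:product}
If $S,S'$ are seeds with $|S|=|S'|$ and $d(S)=d(S')$, then
\begin{equation}\label{eq:transfer}
W_m(S)\,\omega(S')\le2^{O(k)}\,\omega(S)\,W(S').
\end{equation}
\end{lemma}

\begin{proof}
For a set $U$ of at most $2k$ cluster slots and for $b\le8k$, let $\Phi_b(U)$ be the sum of $\varphi(K)$ over all matchings $K$ of cross arcs that avoid $U$ and satisfy $m_1-m_2=d(S)$ and $\bigl||K|-m\bigr|\le b$. Such a $K$ has at most $2m$ arcs, and together with $U$ it occupies at most $3m$ slots.

If type $i$ is not abundant, then every such $K$ has $m_{\ot}\ge m/4$. Otherwise $m_i-m_{\ot}\ge m/2-8k\ge0.42m$. By~\eqref{eq:balance} we would have $i=1$ and $h\ge0.41m$, and (S2) would make type $1$ abundant.

In the next two claims, $x\in(L_i\cup R_{\ot})\setminus U$, $|U|<2k$, and $b\le8k-2$.

\begin{claim}\label{cl:block}
$\omega(x)\,\Phi_b(U)=O\bigl(\Phi_{b+2}(U\cup\{x\})\bigr)$.
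\end{claim}

\begin{claimproof}
Matchings that avoid $x$ are counted on both sides. Let $K$ use $x$, and delete its arc at $x$.

If type $i$ is abundant, add an arc of type $i$ that avoids $U$ and the slots of $K$. There are at least $nm/40$ choices, $\varphi$ changes by a constant factor, and the change can be undone in at most $2mn$ ways. So we lose only a constant factor.

Otherwise, also delete an arc of type $\ot$. There are at least $m/4$ choices, $\varphi$ grows by a factor $\Omega(n^2)$, and the change can be undone in at most $\Delta(x)E_{\ot}$ ways. So we lose a factor $O(\lambda(x))=O(1/\omega(x))$.
\end{claimproof}

\begin{claim}\label{cl:unblock}
$\Phi_b(U\cup\{x\})=O\bigl(\omega(x)\,\Phi_{b+2}(U)\bigr)$.
\end{claim}

\begin{claimproof}
This is trivial if $\omega(x)=1$. Otherwise $\lambda(x)\ge4$. Since $E_{\ot}\le n^2$ and $\Delta(x)\le n$, we have $\Delta(x)\ge4m$ and $E_{\ot}\ge4mn$. Thus, to a matching counted on the left, we can add an arc at $x$ in at least $\Delta(x)/4$ ways and an arc of type $\ot$ in at least $E_{\ot}/4$ ways, while avoiding $U$. This multiplies $\varphi$ by $\Omega(n^{-2})$, and can be undone in at most $2m$ ways. So we gain a factor $\Omega(\lambda(x))=\Omega(1/\omega(x))$.
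\end{claimproof}

Let $U$ and $U'$ be the sets of cluster slots used by $S$ and $S'$. Each has at most $2k$ elements. Remove the slots of $U$ one at a time with Claim~\ref{cl:unblock}, and then add those of $U'$ with Claim~\ref{cl:block}. This gives
\[
\Phi_0(U)\,\omega(S')\le2^{O(k)}\,\omega(S)\,\Phi_{8k}(U').
\]
By Lemma~\ref{lem:weights}, $W_m(S)\le2^{O(k)}n^{-|S|}\Phi_0(U)$ and $n^{-|S'|}\Phi_{8k}(U')\le2^{O(k)}W(S')$. These three inequalities prove~\eqref{eq:transfer}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:draw}]
We first describe polynomially many \emph{target} distributions.

In a tight instance, take the uniform distribution on the seeds of each size. By Lemma~\ref{lem:weights}, seeds of equal size have weights within a factor $2^{O(k)}$ of each other. So each seed $S$ satisfies $W(S)\le2^{O(k)}\pi(S)W^*$ for some target $\pi$.

In a loose instance, group the seeds into classes according to $|S|$ and $d(S)$. For each class and each $m\le\mu n$, take the distribution $\pi$ on the class that is proportional to the following function $\omega$.
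\begin{itemize}
\item If $m\ge100k$, use the product defined above. We need not determine which types are abundant, since we can include a target for each of the four possibilities.
\item If $m<100k$, let $\omega(S)$ be the number of frames $S\cup K$ with $|K|=m$. Within a class, all these frames have the same size $O(k)$, and so have weights within a factor $2^{O(k)}$ of each other. Hence~\eqref{eq:transfer} holds here too. If $\omega$ vanishes on the class, then so does $W_m$, and we omit this target.
\end{itemize}
Summing~\eqref{eq:transfer} over all $S'$ in the class gives $W_m(S)\le2^{O(k)}\pi(S)W^*$. By Lemma~\ref{lem:heavy}, the uniform mixture of all targets satisfies the required inequality. In either kind of instance, $W^*=0$ if there is no target.

It remains to replace each target $\pi$ by a distribution $\pi'$ that we can sample and evaluate, such that $\pi(S)\le2^{O(k)}\log n\cdot\pi'(S)$. Encode a seed by listing its nontrivial paths in increasing order of their first vertices. For a loose instance with $m<100k$, append the arcs of $K$ in increasing order. The \emph{items} of such a string are the vertices listed on the paths and the slots of all listed arcs. There are $O(k)$ of them, from a universe of size $3n$.

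A string is a valid encoding exactly if its items are distinct and it passes the following checks, which can be made in one pass with $O(\log n)$ bits of memory.
\begin{itemize}
\item The arcs are of the permitted kinds and are listed in the right order.
\item The number of interior path vertices that lie in $Z$ is $|Z|$.
\item The numbers of arcs, and of slots used in each $L_i$ and $R_i$, give the required sizes and balance.
\item In a tight instance with two clusters, some listed path is linking, or not all vertices with slots in different clusters are listed. The latter is checked with a counter.
\end{itemize}
The weight of a string is either $1$ or a product over its slots.

Take the colorings of the universe given by Lemma~\ref{lem:hash}. Consider all pairs of a coloring and a valid string whose items receive distinct colors. Dynamic programming over the set of used colors and the memory state computes the total weight of these pairs, and samples a pair proportionally to its weight, in time $2^{O(k)}n^{O(1)}$. Let $\pi'$ be the distribution of the resulting seed. The same computation, with the seed part of the string prescribed, evaluates $\pi'(S)$. Each valid string occurs in at least one pair and in at most $2^{O(k)}\log n$ pairs, which gives the required bound. Let $q$ be the uniform mixture of the distributions $\pi'$.
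\end{proof}

\section{Counting and sampling (proofs of Theorems~\ref{thm:main}--\ref{thm:ratio})}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:exp}]
Find a cluster system by Lemma~\ref{lem:clusters} or Lemma~\ref{lem:expcluster}, and decide by bipartite matching whether the instance is tight or loose. Apply Lemma~\ref{lem:draw}. If it reports $W^*=0$, output $0$.

Otherwise, consider the following idealized trial. Draw $S$ from $q$, and draw a uniformly random cover $M$ extending $S$. Let $X=W(S)/q(S)$ if $M$ is a Hamiltonian cycle. Let $X=0$ if it is not, or if no cover extends $S$.

A Hamiltonian cycle with seed $S$ is drawn with probability $q(S)/W(S)>0$, so $\mathbb E X=\hc(D)$. Lemma~\ref{lem:seed} gives $W^*\le2^{O(k)}n^{O(1)}\hc(D)$. Together with Lemma~\ref{lem:draw}, this yields
\[
0\le X\le B\cdot\hc(D),\qquad\text{where }B=2^{O(k)}n^{O(1)}.
\]
By the Chernoff bound, the average of $O(B\varepsilon^{-2}\log(1/\xi))$ trials lies in $(1\pm\varepsilon/4)\hc(D)$ with probability at least $1-\xi$.

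To implement a trial, use Lemma~\ref{lem:jsv} to draw $M$ and to compute an estimate $\widehat W$ of $W(S)$ with relative error $\varepsilon/10$. The running time depends only polylogarithmically on the inverse failure probability and variation distance. We can therefore make their sum over all trials negligible. This proves (a).

For (b), compute an estimate $\widehat h$ that is within a factor $2$ of $\hc(D)$ with probability at least $1-\varepsilon/10$. Run further trials, and accept a Hamiltonian cycle $M$ with probability $\widehat W/(4B\widehat h\,q(S))$, which is at most $1$. Apart from the negligible errors, a trial accepts each Hamiltonian cycle with probability $(1\pm\varepsilon/10)/(4B\widehat h)$. So with probability $1-\varepsilon/10$ one of the first $O(B\log(2/\varepsilon))$ trials accepts, and the first accepted cycle has the required distribution.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ratio}]
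The digraph is Hamiltonian~\cite{GH}, so bounded $n$ can be handled by increasing $C$. For large $n$, apply the preceding sections with $k=1$ and $Z=\emptyset$.

If the instance is loose, its only seed is empty, and (a) is Lemma~\ref{lem:seed}. If it is tight, every frame has $O(1)$ arcs. There are then $n^{O(1)}$ frames, and by Lemma~\ref{lem:weights} their weights are within a factor $n^{O(1)}$ of each other. The frame of a Hamiltonian cycle is good, so (a) follows from Lemma~\ref{lem:merge}.

For (b), replace each edge by two opposite arcs. Cuckler and Kahn~\cite{CK} proved that a graph of minimum degree $\delta\ge n/2$ has a fractional perfect matching $(x_e)$ with $\sum_ex_e\ln(1/x_e)\ge(n/2)\ln\delta$. Hence the maximum entropy $H=\sum p_{uv}\ln(1/p_{uv})$ of a doubly stochastic matrix $(p_{uv})$ supported on the arcs is at least $n\ln\delta$.

By Lagrange multipliers, the maximizer has the form $p_{uv}=a_ub_v$ on its support. Every cover in its support therefore contributes $\prod_ua_u\prod_vb_v=e^{-H}$ to its permanent. The permanent of a doubly stochastic matrix is at least $n!/n^n$~\cite{Egorychev,Falikman}. So there are at least $e^Hn!/n^n\ge(\delta/n)^n\,n!$ covers, and (b) follows from (a).
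\end{proof}

\section{Remarks and open questions}

Near Dirac's bound, approximate counting and sampling of Hamiltonian cycles can be done with the same single-exponential dependence on $k$ as in the known decision algorithms. We have not optimized the constants. The base $c$ and the degree of the polynomial in Theorem~\ref{thm:main} are absolute, but very large. A smaller exponent in Theorem~\ref{thm:ratio}(a), or a rapidly mixing chain on the Hamiltonian cycles themselves, could give a practical algorithm. It would also be interesting to remove the randomness.

Our switchings need all but $k$ vertices to have linear degree. The conditions of Ore, P\'osa, and Chv\'atal allow many vertices of much smaller degree, and we leave these cases open.

\begin{question}
Is there an FPRAS for the number of Hamiltonian cycles in graphs that satisfy Ore's condition, or more generally Chv\'atal's condition?
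\end{question}

\end{document}
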